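\documentclass[oneside,english]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{The two-thirds law for the magnetoresistance of a random conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homogeneous Drude conductor has no magnetoresistance. Dreizin and Dykhne
predicted that random variations in the density of carriers, however weak,
make the transverse resistance of a three-dimensional sample grow like
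$B^{2/3}$ in a strong magnetic field $B$. We prove this law, with upper and
lower bounds that agree up to constants uniformly in the strength of the
disorder. The result covers Lipschitz media with a finite range of dependence,
subject to a non-degeneracy condition that we show is necessary. It also covers
two-phase composites with randomly placed spherical inclusions. The proof treats
the fluctuating Hall current as advection by an incompressible flow. Both bounds
then come from a non-local Dirichlet principle, which we test with fields built
from the medium on a hierarchy of scales.
\end{abstract}

\maketitle

\section{Introduction}

Pass a current through a piece of metal, apply a magnetic field at right angles
to it, and turn the field up. Does the resistance keep growing? For a
homogeneous sample with one kind of carrier, the Drude model says that it does
not grow at all, because the Hall field cancels the Lorentz force. Real samples
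often behave otherwise, and since the work of Herring \cite{Herring} a standard
explanation has been inhomogeneity \cite{BergmanStroud,ParishLittlewood,StroudPan}.
When the density of carriers varies, no uniform Hall field can cancel the Lorentz
force everywhere, and the current is forced to take detours.

Herring expanded in the relative size $\delta$ of the variations and found a
correction to the resistance of order $\delta^{2}B$. The expansion breaks down
once this correction ceases to be small. Dreizin and Dykhne
\cite{DreizinDykhne} argued that beyond this point the resistance of a
three-dimensional sample grows like $(\delta^{2}B)^{2/3}$, so that the
transverse conductivity decays like $B^{-4/3}$ instead of $B^{-2}$. Their
prediction is a classical part of the theory of transport in random media; see
the review \cite{Isichenko}. To our knowledge it has not been proved, and
neither has the weaker claim that the resistance of such a sample is unbounded.

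We prove it here using an idea from the optimal design of fluid flows. In his
study of optimal cooling, Tobasco \cite{Tobasco} couples the advection-diffusion
equation to its adjoint and obtains a dual pair of non-local variational
bounds. He then solves an advection equation approximately, using products of
oscillations whose averages carry a prescribed flux, and refines these from
scale to scale. The fluctuating part of the Hall current acts on the electric
potential exactly as an incompressible flow acts on a temperature, so the same
bounds are available to us. The difference is that our flow cannot be designed.
It is handed to us at random, and only the test functions are ours to choose.

To set up the problem, write points of $\R^{3}$ as $(x,z)$ with $x\in\R^{2}$,
let the magnetic field be $Be_{3}$, and let $Jv=e_{3}\times v$. Carriers with
density $n$ and mobility $\mu$ have the conductivity
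\begin{equation}\label{eq:drude}
\sigma=n\mu\left(e_{3}\otimes e_{3}
+\frac{\Id-e_{3}\otimes e_{3}+\mu BJ}{1+\mu^{2}B^{2}}\right),
\qquad\text{that is,}\qquad
\sigma^{-1}=\frac{1}{n\mu}\Id-\frac{B}{n}J.
\end{equation}
We take
\[
n=1+\delta\psi,\qquad 0<\delta\leq1,\qquad \Lambda^{-1}\leq n,\mu\leq\Lambda,
\]
where $\psi$ and $\mu$ are jointly stationary and ergodic random fields. For each
$p\in\R^{3}$ there is a unique stationary, square-integrable, irrotational
electric field $E$ with mean $p$ whose current $\sigma E$ is solenoidal
\cite[Chapter 7]{JKO}. The effective conductivity and resistivity are defined by
\[
\bar{\sigma}p=\av{\sigma E}\qquad\text{and}\qquad\bar{\rho}=\bar{\sigma}^{-1}.
\]
The transverse resistance is $e\cdot\bar{\rho}e$, where $e$ is a horizontal unit
vector.

We make no further assumption on $\mu$. Of $\psi$ we ask the following.
\begin{itemize}
\item[(H1)] It is bounded and has mean zero, and its restrictions to any two sets
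at distance at least one are independent.
\item[(H2)] The covariance integrated along the magnetic field,
\[
\Gamma(x)=\int_{\R}\E[\psi(0,0)\psi(x,z)]\,dz,
\]
does not vanish identically.
\item[(H3)] For some $C$, all $x\in\R^{2}$ and all $t\in[0,1]$,
\[
\E|\psi(x,0)-\psi(0,0)|^{2}\leq C|x|
\quad\text{and}\quad
\E\left|\int_{0}^{t}\psi(x,z)-\psi(0,z)\,dz\right|^{2}\leq C|x|^{19/10}.
\]
\end{itemize}

\begin{thm}\label{thm:main}
Assume \emph{(H1)--(H3)}. There are positive constants $c$, $C$ and $B_{0}$,
depending only on $\Lambda$ and the law of $\psi$, such that
\[
c\left(1+(\delta^{2}B)^{2/3}\right)\leq e\cdot\bar{\rho}e
\leq C\left(1+(\delta^{2}B)^{2/3}\right)
\]
for all $B\geq B_{0}$, all $\delta\in(0,1]$ and all horizontal unit vectors $e$.
In the same range, $e\cdot\bar{\sigma}e$ is comparable to
$B^{-2}+(\delta/B)^{4/3}$, the longitudinal resistance
$e_{3}\cdot\bar{\rho}e_{3}$ is comparable to one, and the horizontal part of
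$\bar{\rho}e$ lies within $C(1+(\delta^{2}B)^{2/3})$ of $-BJe$.
\end{thm}

\begin{rem}
Hypothesis (H3) holds if $\psi$ is bounded and Lipschitz. It also allows for sharp
interfaces: all three hypotheses hold for a two-phase composite made of
Poisson-distributed balls, at any volume fraction and any finite contrast in
density (Proposition \ref{prop:boolean}). Hypothesis (H2) cannot be dropped. A
Lipschitz medium that satisfies (H1) but not (H2) has bounded resistance
(Proposition \ref{prop:saturation}). So for Lipschitz media with a finite range
of dependence, the resistance either stays bounded or grows like $B^{2/3}$.
\end{rem}

\begin{rem}
The last assertion says that the Hall resistance is that of a uniform sample
with the mean density, up to a relative error $O(B^{-1/3})$. We do not show that
$B^{-2/3}e\cdot\bar{\rho}e$ has a limit. We also make no claim that the exponent
$19/10$ in (H3) is optimal, and insulating inclusions are not covered.
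\end{rem}

The exponent can be anticipated as in \cite{DreizinDykhne}. The equation for the
potential describes a particle that diffuses at unit rate in $z$ and at the tiny
rate $B^{-2}$ in $x$, while drifting with a horizontal incompressible flow whose
stream function is $\delta\psi/B$. In time $\ell^{2}$ the particle explores
$\ell$ independent layers. Its average drift is $(\delta/B)\ell^{-1/2}$, so it
moves sideways by $(\delta/B)\ell^{3/2}$. This continues until it has moved one
correlation length and meets a new stack of layers, which happens when
\begin{equation}\label{eq:ell}
\ell=(B/\delta)^{2/3}.
\end{equation}
If successive steps were independent, the horizontal diffusivity would be
$\ell^{-2}=(\delta/B)^{4/3}$. But they are not, and at this scale the drift is
not a small perturbation. A proof must exclude both trapping and long channels,
with almost no help from horizontal diffusion.

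Our strategy is to reduce both bounds to one construction. The variational
principle asks for a test potential whose Hall current can be made solenoidal by
adding a correction. Vertical corrections are cheap and horizontal ones are
expensive, so the horizontal Hall currents must nearly balance along each
vertical line. Constant test fields leave a large gap: a constant current gives
the lower bound $B^{-2}$ on the conductivity, and for a Lipschitz medium a
constant electric field gives an upper bound of order $B^{-1}$. To close the gap
we let the potential in each thin slab follow the local drift. Its product with
the drift then has a non-zero mean, which can be set to cancel any given flux.
The fluctuations of this product are cancelled by a second generation of thinner
slabs, and so on. Each generation also takes in a finer horizontal scale of the
medium, and this is what lets us treat interfaces.

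The variational principle itself has a long history. For non-symmetric
conductivities it is due to Cherkaev and Gibiansky \cite{CherkaevGibiansky} and
Milton \cite{Milton90}, and for effective diffusivities see
\cite{AvellanedaMajda,FP94}. Rigorous work on the Hall effect in composites has
addressed, among other things, planar media \cite{Milton88}, weak fields
\cite{BrianeMilton} and periodic media \cite{BrianePater}. In two dimensions the
predicted strong-field exponents are different and come from percolation
\cite{Isichenko,SimonHalperin}; Fannjiang and Papanicolaou \cite{FP97} derived
them variationally, assuming facts about level lines. Test functions that are
linear in the disorder underlie the resolvent method \cite{LTV,LQSY}, and
scale-by-scale constructions for random drifts appear in \cite{ABK,CMOW}.
Cancelling an error with the mean of a product of faster oscillations is the
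basic step of convex integration, as in \cite{ModenaSzekelyhidi}. In our version
the oscillations are supplied by the medium.

Section \ref{sec:variational} gives the variational principle and explains how
it controls $\bar{\rho}$. Section \ref{sec:one-scale} reduces the theorem to the
existence of certain test fields and describes their building blocks. Section
\ref{sec:many-scales} assembles the blocks and proves Theorem \ref{thm:main}.
Section \ref{sec:examples} treats composites, media with bounded resistance, and
layered fluid flows.

\subsection{Notation}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $\Lambda$ and the
law of $\psi$, and $X\sim Y$ if also $Y\lesssim X$. The operators $\nabla$,
$\dv$ and $\Delta$ act in the horizontal variable $x$ only. The words
\emph{irrotational} and \emph{solenoidal} always refer to all three variables,
in the sense of distributions. Horizontal vectors are identified with elements
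of $\R^{2}$, the horizontal part of $v$ is $v_{\perp}$, and
$(v\otimes w)y=v(w\cdot y)$. The mean of a stationary field $f$ is $\av{f}$.

\section{Variational bounds on conduction}\label{sec:variational}

Split $\sigma=s+a$ and $\bar{\sigma}=\bar{s}+\bar{a}$ into their symmetric and
antisymmetric parts. All that we use about \eqref{eq:drude} is that, for
$B\geq1$,
\begin{equation}\label{eq:structure}
s\sim\operatorname{diag}(B^{-2},B^{-2},1)
\qquad\text{and}\qquad
a=\left(\frac{1+\delta\psi}{B}+O(B^{-2})\right)J.
\end{equation}
For $p,q\in\R^{3}$ define
\[
\mathcal{E}(p,q)=\inf_{F,G}\,\av{F\cdot sF+(G-aF)\cdot s^{-1}(G-aF)},
\]
where $F$ and $G$ are stationary and square-integrable, $F$ is irrotational with
mean $p$, and $G$ is solenoidal with mean $q$. Any such pair obeys
$\av{F\cdot G}=p\cdot q$ \cite[Chapter 7]{JKO}.

\begin{prop}\label{prop:variational}
For all $p,q\in\R^{3}$,
\[
\mathcal{E}(p,q)=p\cdot\bar{s}p+(q-\bar{a}p)\cdot\bar{s}^{-1}(q-\bar{a}p).
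\]
\end{prop}

\begin{rem}
Minimizing over $G$ first turns the second term into a negative Sobolev norm of
the advection term. With $q$ left free, the result is the analog of the non-local
upper bound in \cite[Proposition 2.1]{Tobasco}. The case $p=0$ plays the role of
the lower bound there. We keep $G$ as an unknown so that the functional stays
local.
\end{rem}

\begin{proof}
Let $E_{+}$ and $E_{-}$ be irrotational fields, with means $p_{+}$ and $p_{-}$,
such that $\sigma E_{+}$ and $\sigma^{T}E_{-}$ are solenoidal. Evaluating
$\av{E_{-}\cdot\sigma E_{+}}$ in two ways shows that
$\av{\sigma^{T}E_{-}}=\bar{\sigma}^{T}p_{-}$. Likewise
$\av{E_{\pm}\cdot sE_{\pm}}=p_{\pm}\cdot\bar{s}p_{\pm}$, so $\bar{s}$ is
positive definite. Set
\[
\xi=\tfrac12(E_{+}+E_{-})\qquad\text{and}\qquad\eta=\tfrac12(E_{+}-E_{-}).
\]
Their means $\bar{\xi}$ and $\bar{\eta}$ can be prescribed freely. The fields
$s\xi+a\eta$ and $s\eta+a\xi$ are solenoidal, with means
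$\bar{s}\bar{\xi}+\bar{a}\bar{\eta}$ and $\bar{s}\bar{\eta}+\bar{a}\bar{\xi}$,
and
\[
\av{\xi\cdot s\xi+\eta\cdot s\eta}
=\bar{\xi}\cdot\bar{s}\bar{\xi}+\bar{\eta}\cdot\bar{s}\bar{\eta}.
\]
For admissible $F$ and $G$, completing the squares gives
\begin{align*}
\av{F\cdot sF+(G-aF)\cdot s^{-1}(G-aF)}
&\geq2\av{F\cdot(s\xi+a\eta)+G\cdot\eta}-\av{\xi\cdot s\xi+\eta\cdot s\eta}\\
&=2p\cdot\bar{s}\bar{\xi}-\bar{\xi}\cdot\bar{s}\bar{\xi}
+2(q-\bar{a}p)\cdot\bar{\eta}-\bar{\eta}\cdot\bar{s}\bar{\eta}.
\end{align*}
Choose $\bar{\xi}=p$ and $\bar{\eta}=\bar{s}^{-1}(q-\bar{a}p)$. The right-hand
side becomes the claimed value, and equality holds for $F=\xi$ and
$G=s\eta+a\xi$.
\end{proof}

Since both $\bar{s}$ and $\bar{s}^{-1}$ appear, upper bounds on $\mathcal{E}$
control the effective coefficients from both sides.

\begin{lem}\label{lem:resistivity}
Let $B^{-2}\leq D\leq2B^{-4/3}$, and suppose that
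\begin{equation}\label{eq:two-bounds}
\mathcal{E}(p,B^{-1}Jp)\lesssim D|p|^{2}
\qquad\text{and}\qquad
\mathcal{E}(0,q)\lesssim D^{-1}|q|^{2}
\end{equation}
for all horizontal $p$ and $q$. If $B$ is large enough, then every horizontal
unit vector $e$ satisfies
\[
e\cdot\bar{\sigma}e\sim D,\qquad
e\cdot\bar{\rho}e\sim B^{2}D,\qquad
|(\bar{\rho}e)_{\perp}+BJe|\lesssim B^{2}D,
\]
and $e_{3}\cdot\bar{\rho}e_{3}\sim1$.
\end{lem}

\begin{proof}
Constant fields give $\mathcal{E}(e_{3},0)+\mathcal{E}(0,e_{3})\lesssim1$. Let
$\Sigma=\operatorname{diag}(D,D,1)$. As $\mathcal{E}$ is a positive quadratic
form,
\[
\mathcal{E}(p,q)\lesssim p\cdot\Sigma p
+(q-B^{-1}Jp)\cdot\Sigma^{-1}(q-B^{-1}Jp)\qquad\forall\,p,q\in\R^{3}.
\]
Compare this with Proposition \ref{prop:variational}. Taking $p=0$ gives
$\bar{s}\gtrsim\Sigma$. Taking $q=B^{-1}Jp$ gives $\bar{s}\lesssim\Sigma$, and
then $|\Sigma^{-1/2}(\bar{a}-B^{-1}J)p|\lesssim|\Sigma^{1/2}p|$. Hence
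\[
\bar{\sigma}=\Sigma^{1/2}(N+\beta J)\Sigma^{1/2},\qquad
\beta=\frac{1}{BD}\geq\frac{B^{1/3}}{2},
\]
where $|N|\lesssim1$ and $y\cdot Ny\gtrsim|y|^{2}$ for all $y$. In particular
$e\cdot\bar{\sigma}e\sim D$.

Let $y=\Sigma^{1/2}\bar{\rho}e$, so that $(N+\beta J)y=D^{-1/2}e$. The vertical
component of this equation gives $|y|\sim|y_{\perp}|$, and the horizontal one
gives
\[
y_{\perp}=-\beta^{-1}D^{-1/2}Je+O(\beta^{-1}|y|).
\]
For large $\beta$ it follows that $|y|\sim BD^{1/2}$. Therefore
$e\cdot\bar{\rho}e=y\cdot Ny\sim B^{2}D$ and
$(\bar{\rho}e)_{\perp}=D^{-1/2}y_{\perp}=-BJe+O(B^{2}D)$.

Finally, $y=\Sigma^{1/2}\bar{\rho}e_{3}$ solves $(N+\beta J)y=e_{3}$. Dotting
with $y$ gives $|y|\lesssim1$, and the vertical component gives $|y|\gtrsim1$.
So $e_{3}\cdot\bar{\rho}e_{3}=y\cdot Ny\sim1$.
\end{proof}

The constant fields $F=0$ and $G=q$ also give
\begin{equation}\label{eq:trivial}
\mathcal{E}(0,q)\lesssim B^{2}|q|^{2}.
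\end{equation}
This is the second bound in \eqref{eq:two-bounds} when $D\sim B^{-2}$. The
remaining cases need test fields that are adapted to the medium.

\section{Test fields on a single scale}\label{sec:one-scale}

\subsection{A change of variables}\label{subsec:change}

Let $\ell$ be as in \eqref{eq:ell}, and set
\[
z=\ell\zeta,\qquad\Psi(x,\zeta)=\ell^{1/2}\psi(x,\ell\zeta),\qquad u=J\nabla\Psi.
\]
For large $\ell$, the field $\Psi$ resembles a white noise in $\zeta$. The drift
$u$ is a distribution, and it will only appear after being mollified in $x$.

Our test fields will be functions of $\psi$ that are stationary under horizontal
translations and under integer translations of $\zeta$. We call such fields
\emph{cell-stationary}. The mean of a cell-stationary field is its expectation
averaged over $\zeta\in[0,1]$, and we write
\[
\|f\|_{r}=\sup_{\zeta}\left(\E|f(0,\zeta)|^{r}\right)^{1/r}.
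\]

\begin{prop}\label{prop:fields}
Assume \emph{(H1)--(H3)}, and let $\ell$ be larger than a constant depending on
the law of $\psi$. For all $p,q\in\R^{2}$ there are cell-stationary,
square-integrable scalar fields $\theta$ and $h$ and a horizontal field $W$ such
that
\begin{equation}\label{eq:flux}
\Psi J(p+\nabla\theta)+W+he_{3}
\end{equation}
is solenoidal in the variables $(x,\zeta)$ and has mean $q$, and
\begin{equation}\label{eq:field-bounds}
\|\nabla\theta\|_{2}+\|\partial_{\zeta}\theta\|_{2}+\|h\|_{2}
+\ell^{1/2}\|W\|_{2}\lesssim|p|+|q|.
\end{equation}
\end{prop}

The proof occupies the rest of this section and the next. To see why the
proposition is what we need, return to the variables $(x,z)$ and put
\[
F=p+\nabla\theta+\ell^{-1}\partial_{\zeta}\theta\,e_{3},\qquad
G=B^{-1}JF+\ell^{-2}(\Psi JF+W)+\ell^{-1}he_{3}.
\]
Then $F$ is irrotational with mean $p$. This makes $JF$ solenoidal, so $G$ is
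solenoidal with mean $B^{-1}Jp+\ell^{-2}q$. Since
$\ell^{-2}\Psi=\delta\psi/B$, it follows from \eqref{eq:structure} that
\[
G-aF=\ell^{-2}W+\ell^{-1}he_{3}+O(B^{-2})JF.
\]
The construction singles out the planes $\zeta\in\mathbb{Z}$. Repeat it with
these planes shifted by $\tau\in[0,1)$ and average over $\tau$. This produces
stationary fields with the same means, and by convexity it preserves the energy
bound. Using \eqref{eq:structure}, \eqref{eq:field-bounds} and
$B^{2}\leq\ell^{3}$, we get
\begin{equation}\label{eq:energy}
\mathcal{E}(p,B^{-1}Jp+\ell^{-2}q)
\lesssim(B^{-2}+\ell^{-2}+B^{2}\ell^{-5})(|p|^{2}+|q|^{2})
\lesssim(B^{-2}+\ell^{-2})(|p|^{2}+|q|^{2}).
\end{equation}

\subsection{Rearranging a flux}\label{subsec:rearranging}

We use two operations on a cell-stationary horizontal field $R$. In all our
applications, $R$ and each of its horizontal derivatives are bounded.

The first is vertical averaging. If $1/d$ is an integer, a \emph{$d$-slab} is
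one of the intervals $[id,(i+1)d)$ in $\zeta$, with $i\in\mathbb{Z}$. Let
$\overline{R}$ be the average of $R$ in $\zeta$ over each $d$-slab. On the slab
that starts at $\zeta_{0}$, put
\begin{equation}\label{eq:h}
h(x,\zeta)=-\int_{\zeta_{0}}^{\zeta}\dv(R-\overline{R})\,d\zeta'.
\end{equation}
This vanishes at both ends of the slab, so $R-\overline{R}+he_{3}$ is solenoidal
and has mean zero.

The second operation discards most of the divergence-free part of $R$ in each
horizontal plane. Let
\[
\Pi R=(1-\Delta)^{-1}(R-\nabla\dv R).
\]

\begin{lem}\label{lem:Pi}
The field $R-\Pi R$ is solenoidal and has mean zero. Uniformly for
$2\leq r\leq240$,
\[
\|\Pi R\|_{r}\lesssim\|R\|_{r}\qquad\text{and}\qquad
\|\nabla\Pi R\|_{r}\lesssim\|R\|_{r}+\|\dv R\|_{r}.
\]
\end{lem}

\begin{proof}
The first claim follows from $R-\Pi R=(1-\Delta)^{-1}(\nabla\dv R-\Delta R)$.
The operator $(1-\Delta)^{-1}$ is convolution with a probability density, so
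$w=(1-\Delta)^{-1}f$ obeys $\|w\|_{r}\leq\|f\|_{r}$. Raise the interior
$W^{2,r}$-estimate for $\Delta w=w-f$ on a disc to the power $r$ and take
expectations. By stationarity,
$\|\nabla w\|_{r}+\|\nabla\nabla w\|_{r}\lesssim\|f\|_{r}$. Apply this with
$f=R$ and with $f=\dv R$.
\end{proof}

\subsection{A building block}\label{subsec:block}

Fix a smooth radial function $\chi$ on $\R^{2}$ that equals one for $|k|\leq1$
and zero for $|k|\geq2$. Let $Q$ be the horizontal convolution with Fourier
symbol $\chi(2k)$. Fix also a non-zero $g\in C_{c}^{\infty}((0,1))$. Given a
$b$-slab $S=[\zeta_{0},\zeta_{0}+b)$, set
$g_{S}(\zeta)=g((\zeta-\zeta_{0})/b)$ and
\[
Y_{S}(x)=b^{-1/2}\int_{S}g_{S}\,Qu\,d\zeta,\qquad
Z_{S}=\frac{Y_{S}}{\sqrt{1+|Y_{S}|^{2}}},\qquad
K=\E[Y_{S}\otimes Z_{S}].
\]
The matrix $K$ is symmetric and does not depend on $x$ or $S$. Our building
block at scale $b$ is the horizontal field
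\begin{equation}\label{eq:A}
A(x,\zeta)=b^{1/2}g_{S}(\zeta)\,K^{-1}QZ_{S}(x)\qquad\text{for }\zeta\in S.
\end{equation}

We will need Rosenthal's inequality, with a constant that grows at most linearly
in the exponent \cite{JSZ}: for independent centered random variables $X_{i}$
and $t\geq2$,
\begin{equation}\label{eq:rosenthal}
\Big\|\sum X_{i}\Big\|_{t}\lesssim
t\Big(\sum\|X_{i}\|_{2}^{2}\Big)^{1/2}+t\Big(\sum\|X_{i}\|_{t}^{t}\Big)^{1/t}.
\end{equation}
The same holds if the even-indexed and the odd-indexed variables each form an
independent family.

\begin{lem}\label{lem:block}
Let $b\ell$ be larger than a constant depending on the law of $\psi$. Then $K$
is invertible and
\begin{equation}\label{eq:A-bounds}
|A|+|\nabla A|\lesssim b^{1/2},\qquad|\partial_{\zeta}A|\lesssim b^{-1/2}.
\end{equation}
Let $P$ be a horizontal convolution with a Schwartz kernel. If $PQ=Q$, then
\begin{equation}\label{eq:A-mean}
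\E\int_{S}Pu\otimes A\,d\zeta=b\,\Id.
\end{equation}
If $PQ=0$, then $\E[P\Psi\,A]$ and $\E[P\Psi\,\nabla A]$ vanish at every point.
\end{lem}

\begin{proof}
In the original variables, $Y_{S}$ is $(b\ell)^{-1/2}$ times a weighted integral
of the bounded field $QJ\nabla\psi$ over a vertical interval of length $b\ell$.
By (H1) and \eqref{eq:rosenthal}, $\E|Y_{S}|^{4}\lesssim1$. As $b\ell\to\infty$,
\[
\E[Y_{S}\otimes Y_{S}]\to\frac{1}{4\pi^{2}}\int g^{2}
\int_{\R^{2}}\chi(2k)^{2}\,\widehat{\Gamma}(k)\,Jk\otimes Jk\,dk.
\]
The function $\widehat{\Gamma}$ is non-negative, and it is real-analytic because
$\Gamma$ has compact support. By (H2) it is positive almost everywhere, so the
limit is positive definite. For a horizontal unit vector $e$, the
Cauchy--Schwarz inequality now gives
\[
e\cdot Ke\geq\frac{\left(\E(e\cdot Y_{S})^{2}\right)^{2}}
{\E\left[(e\cdot Y_{S})^{2}\sqrt{1+|Y_{S}|^{2}}\right]}\gtrsim1.
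\]
Since $|Z_{S}|\leq1$, the bounds \eqref{eq:A-bounds} follow.

By horizontal stationarity, $\E[f\,Qf']=\E[Qf\,f']$ for any two of our fields,
and likewise for $\nabla Q$ up to a sign. This proves the last assertion. It
also shows that the left-hand side of \eqref{eq:A-mean} equals
$b\,\E[Y_{S}\otimes K^{-1}Z_{S}]=b\,\Id$.
\end{proof}

Here is how the block is used. Suppose $V$ is an unwanted flux that is constant
in $\zeta$ on $d$-slabs, where $d\gg b$, and let $\theta=A\cdot V$. Up to the
solenoidal field $J\nabla(\Psi\theta)$, the Hall current $\Psi J\nabla\theta$
equals $-(u\otimes A)V$. By \eqref{eq:A-mean}, its average over a $d$-slab is
close to $-V$. The relative error comes from $d/b$ nearly independent terms, so
it is of order $(b/d)^{1/2}$. We cannot take $b$ very small, because
$\partial_{\zeta}\theta$ is of order $b^{-1/2}V$. To reach the accuracy
$\ell^{-1/2}$ in \eqref{eq:field-bounds}, we must iterate.

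\section{Test fields on many scales}\label{sec:many-scales}

\subsection{The construction}\label{subsec:construction}

By homogeneity we may assume that $|p|+|q|=1$. For $m\geq0$, define the
wavenumber, the averaging length and the block thickness
\[
k_{m}=2^{6m},\qquad d_{m}=2^{-m},\qquad b_{m}=2^{-5m}.
\]
Let $M$ be the integer with
\[
2^{10M}\leq\ell<2^{10(M+1)}.
\]
For $1\leq m\leq M$ we have $b_{m}\ell\geq\ell^{1/2}$, so Lemma \ref{lem:block}
applies. Call the resulting block $A_{m}$. Let $P_{m}$ be the horizontal
convolution with symbol $\chi(k/k_{m})$, and set
\[
\Psi_{\leq m}=P_{m}\Psi,\qquad\Psi_{0}=\Psi_{\leq0},\qquad
\Psi_{m}=\Psi_{\leq m}-\Psi_{\leq m-1}\quad(m\geq1).
\]
Let $u_{\leq m}=J\nabla\Psi_{\leq m}$ and $u_{m}=J\nabla\Psi_{m}$. Note that
$P_{m}Q=Q$ for every $m\geq0$.

We now define potentials $\Theta_{m}$ and residual fluxes $R_{m}$. Throughout,
$\overline{R}_{m}$ is the average of $R_{m}$ over $d_{m}$-slabs, and $h_{m}$ is
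the corresponding vertical flux \eqref{eq:h}. Start with
\[
\Theta_{0}=p\cdot x,\qquad R_{0}=\Psi_{0}Jp-q,\qquad V_{0}=\Pi\overline{R}_{0}.
\]
For $1\leq m\leq M$, let
\begin{equation}\label{eq:recursion}
\begin{aligned}
\theta_{m}&=A_{m}\cdot V_{m-1}, &
\Theta_{m}&=\Theta_{m-1}+\theta_{m},\\
R_{m}&=(\Id-u_{\leq m}\otimes A_{m})V_{m-1}+\Psi_{m}J\nabla\Theta_{m-1},\qquad &
V_{m}&=\Pi\overline{R}_{m}.
\end{aligned}
\end{equation}
The field $V_{m-1}$ is constant in $\zeta$ on $d_{m-1}$-slabs, and $A_{m}$
vanishes near their ends. So $\theta_{m}$ has no jumps. After step $M$ we stop
changing the potential, and only set
\[
R_{m}=\Psi_{m}J\nabla\Theta_{M}\qquad\text{for }M<m\leq10M.
\]
Our test fields are
\begin{equation}\label{eq:test-fields}
\theta=\sum_{m=1}^{M}\theta_{m},\qquad
h=\sum_{m=0}^{10M}h_{m},\qquad
W=-V_{M}-\sum_{m=M+1}^{10M}\overline{R}_{m}
-(\Psi-\Psi_{\leq10M})J\nabla\Theta_{M}.
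\end{equation}

\begin{lem}\label{lem:solenoidal}
With these choices, the field \eqref{eq:flux} is solenoidal and has mean $q$.
\end{lem}

\begin{proof}
We have $-\theta_{m}u_{\leq m}=\Psi_{\leq m}J\nabla\theta_{m}
-J\nabla(\Psi_{\leq m}\theta_{m})$. So for $1\leq m\leq M$,
\[
R_{m}-V_{m-1}+J\nabla(\Psi_{\leq m}\theta_{m})
=\Psi_{\leq m}J\nabla\Theta_{m}-\Psi_{\leq m-1}J\nabla\Theta_{m-1}.
\]
Summing over $m$ and using \eqref{eq:test-fields}, we find that
\[
\Psi J\nabla\Theta_{M}+W+he_{3}-q
=\sum_{m=0}^{10M}(R_{m}-\overline{R}_{m}+h_{m}e_{3})
+\sum_{m=0}^{M}(\overline{R}_{m}-V_{m})
+\sum_{m=1}^{M}J\nabla(\Psi_{\leq m}\theta_{m}).
\]
By Section \ref{subsec:rearranging}, every term on the right is solenoidal and
has mean zero.
\end{proof}

\subsection{Bounds on the test fields}\label{subsec:bounds}

Each residual is a sum of products. One factor is a rapidly oscillating function
of the medium, and the other is constant in $\zeta$ on $d_{m}$-slabs. The two
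factors are not independent, so we separate them by H\"older's inequality. This
calls for high moments of the oscillating factors.

\subsubsection{The oscillating factors}

For $t\geq2$, let
\[
L_{m}(t)=t^{2}\left(k_{m}^{1/20}
+\frac{k_{m}}{(d_{m}\ell)^{1/2}}\left(d_{m}\ell\,k_{m}^{-19/10}\right)^{1/t}\right).
\]

\begin{lem}\label{lem:moments}
Let $0\leq m\leq10M$ and $t\geq2$. Let $I$ be a subinterval of a $d_{m}$-slab
that shares its lower endpoint, and let $f$ be $k_{m}\Psi_{m}$ or a component of
$u_{m}$. Then, with constants independent of $m$, $j$, $t$ and $I$:
\begin{enumerate}
\item[(a)] $\displaystyle\Big\|\int_{I}f\,d\zeta\Big\|_{t}\lesssim L_{m}(t)\,d_{m}^{1/2}$.
\item[(b)] If $1\leq j\leq M$ and $j<m$, then
\[
\Big\|\int_{I}fA_{j}\,d\zeta\Big\|_{t}+\Big\|\int_{I}f\nabla A_{j}\,d\zeta\Big\|_{t}
\lesssim L_{m}(t)\,(b_{j}d_{m})^{1/2}.
\]
\item[(c)] If $1\leq m\leq M$, then
\[
\Big\|\int_{I}\Id-u_{\leq m}\otimes A_{m}\,d\zeta\Big\|_{t}
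+\Big\|\int_{I}u_{\leq m}\cdot\nabla A_{m}\,d\zeta\Big\|_{t}
\lesssim L_{m}(t)\,(b_{m}d_{m})^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $k=k_{m}$ and $\nu=d_{m}\ell$, and note that $\nu\geq1$. Let $f$ be as in
the statement, or a component of $u_{\leq m}$. We work in the original variable
$z$, with $\varphi(x,z)=\ell^{-1/2}f(x,z/\ell)$. This field has mean zero and is
bounded by a multiple of $k$. Its value at height $z$ depends only on the medium
at that height.

We claim that, for every vertical interval $I'$ of length at most one,
\begin{equation}\label{eq:unit}
\Big\|\int_{I'}\varphi\,dz\Big\|_{2}\lesssim k^{1/20}.
\end{equation}
For $m=0$ this is clear. For $m\geq1$, we obtain $\varphi$ by convolving $\psi$
with $k^{3}\phi(kx)$, where $\phi$ is one of finitely many Schwartz functions
with integral zero. So (H3) bounds the left-hand side by a multiple of
$\int k^{3}|\phi(kx)||x|^{19/20}\,dx\lesssim k^{1/20}$. Integrating by parts
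extends \eqref{eq:unit} to integrals against a deterministic weight whose
supremum and total variation are $O(1)$.

Now let $X$ be the integral of $\varphi$, with or without such a weight, over an
interval of length at most $\nu'$, where $\nu'\geq1$. Cut the interval into
pieces of unit length. Each piece contributes a centered variable that is $O(k)$
and has variance $O(k^{1/10})$. By (H1) and \eqref{eq:rosenthal},
\begin{equation}\label{eq:X}
\|X\|_{2}\lesssim\sqrt{\nu'}\,k^{1/20},\qquad
\|X\|_{t}\lesssim t\sqrt{\nu'}\,k^{1/20}+tk\left(\nu'k^{-19/10}\right)^{1/t}.
\end{equation}
Since $\int_{I}f\,d\zeta=\ell^{-1/2}\int_{\ell I}\varphi\,dz$, taking
$\nu'=\nu$ proves (a).

For (b), cut $I$ along the $b_{j}$-slabs $S_{i}$. All the pieces except possibly
the last are whole slabs. By \eqref{eq:A}, the $i$th piece contributes
$\ell^{-1/2}b_{j}^{1/2}X_{i}Z_{i}$. Here $Z_{i}$ is bounded, and $X_{i}$ obeys
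\eqref{eq:X} with numbers $\nu_{i}\geq1$ such that $\sum\nu_{i}\leq2\nu$. The
product $X_{i}Z_{i}$ depends only on the medium in $S_{i}$. As $b_{j}\ell\geq1$,
alternate products are independent. They are also centered. Indeed $m\geq1$, so
$(P_{m}-P_{m-1})Q=0$ and the last part of Lemma \ref{lem:block} applies. Using
\eqref{eq:rosenthal} again, along with $\sum\nu_{i}^{t/2}\leq(2\nu)^{t/2}$, we get
\[
\Big\|\sum X_{i}Z_{i}\Big\|_{t}\lesssim
t^{2}\left(\sqrt{\nu}\,k^{1/20}+k\left(\nu k^{-19/10}\right)^{1/t}\right)
=\sqrt{\nu}\,L_{m}(t).
\]
This is (b).

The same argument, with $j=m$, bounds the fluctuations of the integrals in (c)
about their expectations. The expectation of
$u_{\leq m}\cdot\nabla A_{m}=\dv(A_{m}\otimes u_{\leq m})$ is zero by
stationarity. In the first integral, each whole slab has expectation zero by
\eqref{eq:A-mean}. By the first bound in \eqref{eq:X}, an incomplete slab has
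expectation at most a multiple of
$b_{m}k^{1/20}\leq L_{m}(t)(b_{m}d_{m})^{1/2}$.
\end{proof}

We use two bounds on $L_{m}$. The first one is for large exponents:
\begin{equation}\label{eq:L-large}
L_{m}(t)\lesssim t^{2}\,2^{3m/2}\qquad\text{for }0\leq m\leq M\text{ and }t\geq2.
\end{equation}
To check it, consider the second term in the parentheses defining $L_{m}$. If
$d_{m}\ell k_{m}^{-19/10}\geq1$, it is at most $k_{m}^{1/20}=2^{3m/10}$.
Otherwise it is at most
$k_{m}(d_{m}\ell)^{-1/2}=2^{13m/2}\ell^{-1/2}\leq2^{3m/2}$. The second bound is
for the exponent $t_{*}$ defined by $1/t_{*}+1/120=1/2$, that is,
$t_{*}=120/59$:
\begin{equation}\label{eq:L-small}
L_{m}(t_{*})\lesssim2^{2m/5}\qquad\text{for }0\leq m\leq10M.
\end{equation}
It holds because $d_{m}\ell\geq1$ and
$6\left(1-\frac{19}{10}\cdot\frac{59}{120}\right)=0.395<\frac25$.

\subsubsection{The potential}

Define exponents $r_{m}$ and $t_{m}$ by
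\[
r_{0}=240,\qquad\frac{1}{r_{m}}=\frac{1}{r_{m-1}}+\frac{1}{t_{m}},\qquad
t_{m}=480m^{2}.
\]
Since $\sum1/t_{m}<1/240$, we have $120\leq r_{m}\leq240$ for all $m$. For
$1\leq m\leq M$, let
\[
\alpha_{m}=b_{m}^{1/2}\left(\|V_{m-1}\|_{r_{m-1}}+\|\nabla V_{m-1}\|_{r_{m-1}}\right),
\qquad
\gamma_{m}=b_{m}^{1/2}\|V_{m-1}\|_{r_{m-1}},\qquad
H_{m}=1+\sum_{j=1}^{m}\alpha_{j}.
\]

\begin{lem}\label{lem:potential}
For $1\leq m\leq M$, we have $H_{m}\lesssim1$ and $\gamma_{m}\lesssim k_{m}^{-1}$.
Consequently,
\[
\|\theta\|_{120}+\|\nabla\theta\|_{120}+\|\partial_{\zeta}\theta\|_{120}\lesssim1.
\]
\end{lem}

\begin{proof}
Let $1\leq m\leq M$. We have
\[
\nabla\Theta_{m-1}=p+\sum_{j<m}\nabla(A_{j}\cdot V_{j-1}),
\]
and, because $\dv u_{\leq m}=0$,
\[
\dv R_{m}=\sum_{i,i'}(\Id-u_{\leq m}\otimes A_{m})_{ii'}\,\partial_{i}(V_{m-1})_{i'}
-(u_{\leq m}\cdot\nabla A_{m})\cdot V_{m-1}-u_{m}\cdot\nabla\Theta_{m-1}.
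\]
The slabs are nested, so $V_{0},\dots,V_{m-1}$ and their gradients are constant
in $\zeta$ on each $d_{m}$-slab. They can therefore be taken outside any integral
over an interval $I$ as in Lemma \ref{lem:moments}. The integrals that remain are
exactly the ones estimated in that lemma. If $1/r\geq1/t+1/r_{m-1}$, H\"older's
inequality gives
\begin{equation}\label{eq:R}
\Big\|\int_{I}R_{m}\,d\zeta\Big\|_{r}\lesssim
L_{m}(t)\,d_{m}^{1/2}\left(\gamma_{m}+k_{m}^{-1}H_{m}\right),
\qquad
\Big\|\int_{I}\dv R_{m}\,d\zeta\Big\|_{r}\lesssim L_{m}(t)\,d_{m}^{1/2}H_{m}.
\end{equation}

Take $I$ to be a whole slab, with $t=t_{m}$ and $r=r_{m}$. By
\eqref{eq:L-large},
\[
b_{m+1}^{1/2}\,d_{m}^{-1/2}L_{m}(t_{m})\lesssim
2^{-2m}\cdot m^{4}2^{3m/2}=m^{4}2^{-m/2}=:\epsilon_{m}.
\]
Since $\gamma_{m}\leq H_{m}$, Lemma \ref{lem:Pi} and \eqref{eq:R} imply that
\[
\alpha_{m+1}\lesssim\epsilon_{m}H_{m}\qquad\text{and}\qquad
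k_{m+1}\gamma_{m+1}\lesssim\epsilon_{m}\left(k_{m}\gamma_{m}+H_{m}\right)
\]
for $1\leq m<M$. At the first step, Lemma \ref{lem:Pi} and Lemma
\ref{lem:moments}(a) with $m=0$ give $\gamma_{1}\leq\alpha_{1}\lesssim1$.

The first recursion says that $H_{m+1}\leq(1+C\epsilon_{m})H_{m}$. As
$\sum\epsilon_{m}<\infty$, the numbers $H_{m}$ are bounded. As
$\epsilon_{m}\to0$, the second recursion then shows that $k_{m}\gamma_{m}$ is
bounded. Finally, by \eqref{eq:A-bounds},
\[
\|\theta_{m}\|_{120}+\|\nabla\theta_{m}\|_{120}\lesssim\alpha_{m}
\qquad\text{and}\qquad
\|\partial_{\zeta}\theta_{m}\|_{120}\lesssim\frac{\gamma_{m}}{b_{m}}\lesssim2^{-m}.
\]
Summing over $m$ completes the proof.
\end{proof}

\subsubsection{The correcting fluxes}

\begin{lem}\label{lem:fluxes}
We have $\|h\|_{2}\lesssim1$ and $\|W\|_{2}\lesssim\ell^{-1/2}$.
\end{lem}

\begin{proof}
For $1\leq m\leq M$, apply \eqref{eq:R} with $r=2$ and $t=t_{*}$. Lemma
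\ref{lem:potential} and \eqref{eq:L-small} give
\begin{equation}\label{eq:R2}
\Big\|\int_{I}R_{m}\,d\zeta\Big\|_{2}\lesssim2^{2m/5}d_{m}^{1/2}k_{m}^{-1},
\qquad
\Big\|\int_{I}\dv R_{m}\,d\zeta\Big\|_{2}\lesssim2^{2m/5}d_{m}^{1/2}.
\end{equation}
The same bounds hold for $m=0$, by Lemma \ref{lem:moments}(a). They also hold for
$M<m\leq10M$. There $R_{m}=\Psi_{m}J\nabla\Theta_{M}$ and
$\dv R_{m}=-u_{m}\cdot\nabla\Theta_{M}$, so we use parts (a) and (b) of Lemma
\ref{lem:moments} together with $H_{M}\lesssim1$.

By \eqref{eq:h} and the second bound in \eqref{eq:R2},
$\|h_{m}\|_{2}\lesssim2^{-m/10}$. This sums to $\|h\|_{2}\lesssim1$. The first
bound gives
\[
\|\overline{R}_{m}\|_{2}\lesssim2^{2m/5}\cdot2^{m/2}\cdot2^{-6m}\leq2^{-5m}.
\]
Hence, by Lemma \ref{lem:Pi},
\[
\|V_{M}\|_{2}+\sum_{m=M+1}^{10M}\|\overline{R}_{m}\|_{2}
\lesssim2^{-5M}\lesssim\ell^{-1/2}.
\]

It remains to bound the last term in $W$. The first half of (H3) gives
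$\|\psi-P_{10M}\psi\|_{2}\lesssim k_{10M}^{-1/2}\lesssim\ell^{-3}$. This
difference is bounded, so interpolation gives
$\|\psi-P_{10M}\psi\|_{t_{*}}\lesssim\ell^{-6/t_{*}}\leq\ell^{-2}$. Therefore
\[
\|(\Psi-\Psi_{\leq10M})J\nabla\Theta_{M}\|_{2}
\lesssim\ell^{1/2}\,\ell^{-2}\,\|\nabla\Theta_{M}\|_{120}\lesssim\ell^{-3/2}.
\qedhere
\]
\end{proof}

Lemmas \ref{lem:solenoidal}, \ref{lem:potential} and \ref{lem:fluxes} together
prove Proposition \ref{prop:fields}.

\subsection{The two-thirds law}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\ell\geq B^{2/3}$, Proposition \ref{prop:fields} applies for all
$\delta\in(0,1]$ once $B$ is large. So \eqref{eq:energy} holds. Let
\[
D=B^{-2}+\ell^{-2}=B^{-2}+(\delta/B)^{4/3},
\]
which lies between $B^{-2}$ and $2B^{-4/3}$. Taking $q=0$ in \eqref{eq:energy}
gives the first bound in \eqref{eq:two-bounds}. Taking $p=0$ gives
$\mathcal{E}(0,q)\lesssim D\ell^{4}|q|^{2}$. If $\ell\leq B$, then
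$D\ell^{4}\leq4/D$ and this is the second bound in \eqref{eq:two-bounds}. If
$\ell>B$, then $B^{2}\leq2/D$ and the second bound follows from
\eqref{eq:trivial}. Now apply Lemma \ref{lem:resistivity}, and note that
$B^{2}D=1+(\delta^{2}B)^{2/3}$.
\end{proof}

\section{Composites, saturation and layered flows}\label{sec:examples}

We first check the hypotheses for a standard model of a two-phase composite.

\begin{prop}\label{prop:boolean}
Let $U$ be the union of the balls of radius $1/2$ centered at the points of a
Poisson process of intensity $\lambda>0$ in $\R^{3}$. Any non-zero multiple of
$\mathbf{1}_{U}-\av{\mathbf{1}_{U}}$ satisfies \emph{(H1)--(H3)}.
\end{prop}

\begin{proof}
It suffices to treat $\psi=\mathbf{1}_{U}-\av{\mathbf{1}_{U}}$, for which (H1) is
clear. The covariance of $\psi$ at two points is
$e^{-2\lambda v}(e^{\lambda v'}-1)$, where $v$ is the volume of a ball and $v'$
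is the volume shared by the two balls centered at these points. It is
non-negative, and positive at distances less than one. This gives (H2).

For (H3) we may assume $|x|\leq1$. If $\psi(x,0)\neq\psi(0,0)$, then some ball
contains exactly one of the two points. This has probability $O(|x|)$. Next, let
$w(y)=2(1/4-|y|^{2})_{+}^{1/2}$ be the length of a vertical chord at horizontal
offset $y$ from the center of a ball. The vertical chords of a ball all have
their midpoints at the same height, so
\[
\int_{0}^{1}|\psi(x,z)-\psi(0,z)|\,dz\leq\sum|w(y-x)-w(y)|,
\]
where the sum is over the Poisson points $(y,z')$ with $|z'|\leq2$. The second
moment of this sum is
\[
4\lambda\int|w(y-x)-w(y)|^{2}\,dy
+\left(4\lambda\int|w(y-x)-w(y)|\,dy\right)^{2}.
\]
The second term is $O(|x|^{2})$, since $\nabla w$ is integrable. For the first,
let $d(y)$ be the distance from $y$ to the circle $|y|=1/2$. The integrand is
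$O(|x|)$ where $d(y)\leq2|x|$. Elsewhere it is $O(|x|^{2}/d(y))$ inside the
circle and zero outside. So the first term is $O(|x|^{2}\log(2/|x|))$, which is
$O(|x|^{19/10})$.
\end{proof}

If the fluctuations cancel along the magnetic field, no adapted potential is
needed and the resistance stays bounded.

\begin{prop}\label{prop:saturation}
Let $\psi$ be uniformly Lipschitz and satisfy \emph{(H1)}, and suppose that
$\Gamma\equiv0$. Then $e\cdot\bar{\rho}e\sim1$ for all large $B$ and all
horizontal unit vectors $e$.
\end{prop}

\begin{proof}
Let $p$ be a horizontal unit vector. Working in the original variables, apply the
vertical averaging of Section \ref{subsec:rearranging} to $R=\psi Jp$, with slabs
of thickness $B^{2}$. By (H1), $\E|\overline{R}|^{2}\lesssim B^{-2}$.

To bound $h$, let $v=\dv R=Jp\cdot\nabla\psi$ and $c(z)=\E[v(0,0)v(0,z)]$. The
function $c$ is bounded and supported in $[-1,1]$. By dominated convergence,
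\[
\int c(z)\,dz=\lim_{\tau\to0}\frac{2\Gamma(0)-\Gamma(\tau Jp)-\Gamma(-\tau Jp)}{\tau^{2}}=0.
\]
Hence $\E|\int_{0}^{t}v\,dz|^{2}=\int_{-t}^{t}(t-|z|)c(z)\,dz$ is bounded
uniformly in $t$, and so $\E h^{2}\lesssim1$.

Now test $\mathcal{E}$ with $F=p$ and
$G=B^{-1}Jp+(\delta/B)(R-\overline{R}+he_{3})$, averaged over shifts of the
slabs. By \eqref{eq:structure},
\[
\mathcal{E}(p,B^{-1}Jp)\lesssim B^{-2}+\av{|\overline{R}|^{2}}+B^{-2}\av{h^{2}}
\lesssim B^{-2}.
\]
Together with \eqref{eq:trivial}, this lets us apply Lemma \ref{lem:resistivity}
with $D=B^{-2}$.
\end{proof}

Finally, since the proof of Theorem \ref{thm:main} used only
\eqref{eq:structure}, it also applies to advection-diffusion. Matheron and de
Marsily \cite{MatheronDeMarsily} observed that a tracer in a perfectly layered
random flow spreads faster than diffusively. If the layers have a large but
finite horizontal extent $L$, the spreading is eventually diffusive, and we can
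say at what rate.

\begin{prop}\label{prop:layered}
Let $\psi$ satisfy \emph{(H1)--(H3)}, and consider
\[
\partial_{t}T+\delta\,(J\nabla\psi)(x/L,z)\cdot\nabla T=\Delta T+\partial_{z}^{2}T
\]
with $0<\delta\leq1$. For all large $L$, the effective diffusivity in any
horizontal direction is comparable to $1+(\delta^{2}L)^{2/3}$.
\end{prop}

\begin{proof}
In the variables $(x/L,z)$, the equation is in divergence form with the matrix
\[
\operatorname{diag}(L^{-2},L^{-2},1)+(\delta/L)\psi J.
\]
Adding the constant matrix $L^{-1}J$ does not change the symmetric part of the
effective matrix, and it gives \eqref{eq:structure} with $B=L$. So
$e\cdot\bar{s}e\sim L^{-2}+(\delta/L)^{4/3}$. Undoing the change of variables
multiplies this by $L^{2}$.
\end{proof}

\end{document}
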